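\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Uniqueness and exponential mixing for the triangular Ising antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ising antiferromagnet on the triangular lattice has a unique Gibbs measure at every positive temperature, and that the influence of an arbitrary boundary condition decays exponentially. As a consequence, the loop $O(1)$ model on the hexagonal lattice has macroscopic loops for every edge weight $x>1$. The proof combines the dimer representation with the XOR trick. Its main ingredient is that any two external edges lie on a loop through the ghost which runs almost entirely inside the symmetric difference of two independent samples.
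\end{abstract}

\maketitle

\section{Introduction and main result}

The Ising antiferromagnet on the triangular lattice is the standard example of a frustrated spin system. Wannier \cite{Wan} and Houtappel \cite{Hou} computed its free energy in 1950 and found no singularity at positive temperature. Stephenson \cite{Ste} later computed the two-point function of the state obtained from periodic boundary conditions. One therefore expects a single Gibbs measure at every positive temperature. The exact solution does not show this, because it concerns one boundary condition. The FKG and Griffiths inequalities, which control all other boundary conditions in the ferromagnet, fail here. Dobrushin's criterion \cite{Dob} gives uniqueness at high temperature, but we know of no proof that reaches low temperatures. At zero temperature uniqueness is false, since the ground states are lozenge tilings and the boundary can impose their slope. In this paper we prove uniqueness, with an exponential rate, at all positive temperatures.

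Let $\T$ be the triangular lattice, with vertex set $\Z^2$ and edges in the directions $e_1$, $e_2$ and $e_1-e_2$. Distances are measured in the $\ell^\infty$ norm. Let $\Lambda_n:=[-n,n]^2\cap\Z^2$ and let $\partial\Lambda_n$ be its boundary cycle. The antiferromagnet at inverse temperature $\beta>0$ with boundary condition $\xi\in\{\pm1\}^{\partial\Lambda_n}$ is the probability measure on $\{\pm1\}^{\Lambda_n}$ given by
\[
\mu_n^\xi(\sigma)\propto\mathbf 1[\sigma|_{\partial\Lambda_n}=\xi]\,\exp\Big[-\beta\sum_{uv}\sigma_u\sigma_v\Big],
\]
where the sum runs over the edges of $\T$ in $\Lambda_n$.

\begin{theorem}\label{thm:main}
For every $\beta\in(0,\infty)$ there are a Gibbs measure $\mu$ and constants $c,C\in(0,\infty)$ such that
\[
\left|\frac{\mu^\xi_{2n}(\sigma|_{\Lambda_n}=\pi)}{\mu(\sigma|_{\Lambda_n}=\pi)}-1\right|\le Ce^{-cn},\qquad\forall n\ge1,\ \forall\xi\in\{\pm1\}^{\partial\Lambda_{2n}},\ \forall\pi\in\{\pm1\}^{\Lambda_n}.
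\]
In particular, $\mu$ is the only Gibbs measure.
\end{theorem}

The domain walls of $\sigma$ form the loop $O(1)$ model on the hexagonal lattice with edge weight $x=e^{2\beta}>1$. This model is predicted to behave like critical percolation for all $x>1$. Beffara and Gayet \cite{BG} proved box-crossing estimates for $x$ close to $1$. Crawford, Glazman, Harel and Peled \cite{CGHP} proved that macroscopic loops exist for $x\le\sqrt3$, and Glazman and Rey \cite{GR} studied $x=\infty$. For weights $x\le1$ on $\Z^d$, uniqueness and ratio mixing in the supercritical phase are due to Hansen and Klausen \cite{HK}. Our proof gives macroscopic loops for all $x>1$.

\begin{corollary}\label{cor:loops}
For every $\beta\in(0,\infty)$, $n\ge1$ and $\xi$, with $\mu^\xi_{6n}$-probability at least $\frac12-Ce^{-cn}$ the box $\Lambda_{3n}$ contains a domain wall of diameter at least $n/2$.
\end{corollary}

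We do not prove box-crossing estimates, or the absence of infinite clusters.

The proof of Theorem \ref{thm:main} runs as follows. Spin configurations correspond to dimer configurations, so probabilities are Pfaffians of an inverse Kasteleyn matrix. In the full plane this inverse decays exponentially. In a box, the inverse is exponentially close to the full-plane one away from the boundary, provided that its entries are at most $e^{o(n)}$. These entries are bounded by ratios of partition functions with different sources. The obvious bound on such a ratio is $e^{Cn}$, which is too weak at low temperature.

To improve it, we use the XOR trick, as Jiang and Klausen \cite{JK} do in a different form. For the near-critical ferromagnet, they find loops in the random-cluster configuration made of a long path and two external edges to a ghost vertex. They then XOR a uniform even subgraph with these loops, which does not change its law. In our setting the ghost is the exterior of the box, and XOR-ing with a loop through the ghost changes the boundary condition. The random-cluster graph is too sparse at low temperature to supply such loops. We take them instead from the symmetric difference of two independent samples, where XOR-ing both samples preserves their joint weight. We show that, under any boundary condition, a loop through two given external edges needs to leave this symmetric difference only $o(n)$ times on average. This gives the bound $e^{o(n)}$.

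\section{Proof of the main result}

We fix $\beta$ and put $w:=e^{-2\beta}\in(0,1)$. The constants $c,C$ depend only on $\beta$ and may change from line to line.

\subsection{Graphical representations of the antiferromagnet}

\subsubsection*{Odd subgraphs}
We view the triangles of $\T$ as the vertices of the hexagonal lattice, and identify each edge of $\T$ with the dual edge that crosses it. Let $O(\sigma)$ be the set of \emph{monochromatic} edges, that is, edges whose endpoints have equal spins. The weight of $\sigma$ is proportional to $w^{|O(\sigma)|}$. Every triangle has one or three sides in $O(\sigma)$. Conversely, in a box, every edge set with this property equals $O(\sigma)$ for exactly two configurations $\pm\sigma$.

Throughout, $D$ is one of two sets of triangles. The \emph{disc} consists of the triangles of $\Lambda_{2n}$, and the \emph{annulus} of those that are not triangles of $\Lambda_n$. An edge is \emph{internal} if both of its triangles are in $D$, and \emph{external} if exactly one is. We think of external edges as joining $D$ to a ghost vertex. A \emph{boundary triangle} is a triangle of $D$ with an external side. For a set $O$ of internal edges, let $\partial O$ be the set of triangles with an odd number of sides in $O$. For $A\subset D$, define
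\[
Z^A:=\sum_{O:\,\partial O=A}w^{|O|},\qquad \ell^A(O):=\frac{w^{|O|}\,\mathbf 1[\partial O=A]}{Z^A}.
\]
We write $A\sd t$ for the symmetric difference of $A$ and $\{t\}$.

\emph{Boundary spins} for $D$ are a configuration $\xi$ on $\partial\Lambda_{2n}$ and, in the case of the annulus, also a configuration $\pi$ on $\Lambda_n$. They determine the set $A$ of triangles in $D$ with an even number of monochromatic external sides. The sets $O$ with $\partial O=A$ are then in bijection with the spin configurations that equal $\xi$ on $\partial\Lambda_{2n}$ and, for the annulus, equal $\pi$ or $-\pi$ on $\Lambda_n$.

\subsubsection*{Dimers}
The Fisher graph $\F$ \cite{Fis} has one vertex for each side of each triangle. The three vertices of a triangle are joined pairwise by \emph{short} edges of weight $1$. The two vertices belonging to an edge of $\T$ are joined by a \emph{long} edge of weight $w$. The faces of $\F$ are small triangles and dodecagons, with one dodecagon around each site of $\T$. Each $\sigma$ gives a perfect matching $M(\sigma)$ of $\F$ whose long edges are $O(\sigma)$.

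Orient the short edges clockwise around their small triangle, and the long edges from upward to downward triangles. Then every face has exactly three clockwise edges. Let $K$ be the antisymmetric matrix with $K(u,v)$ equal to the weight of $uv$ when this edge points from $u$ to $v$. For a finite set $U$ of vertices, let $K_U$ be the restriction of $K$, and let $Z(U)$ be the total weight of the perfect matchings of $U$. The Pfaffian $\Pf K_U$ is a signed sum of these weights. We use three standard facts \cite{Kas,Ken}.
\begin{enumerate}
\item[(P1)] If two perfect matchings of $U$ differ along a single cycle, their terms in $\Pf K_U$ have the same sign if and only if the cycle encloses an even number of vertices of $\F$.
\item[(P2)] If $K_U$ is invertible, then $K_U^{-1}(u,v)=\pm\Pf K_{U\setminus\{u,v\}}/\Pf K_U$ for $u\neq v$.
\item[(P3)] Let $S$ be a set of disjoint edges with vertex set $V$ and total weight $w(S)$, the product of its edge weights. If $K_U$ is invertible, the terms of the matchings containing $S$ add up to $\pm w(S)\Pf K_U\cdot\Pf (K_U^{-1})_V$. The sign depends only on $S$ and on the orientation of its edges.
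\end{enumerate}
The last two facts are algebraic and hold for any orientation.

Given $D$ and boundary spins, let $U$ consist of the vertices of the triangles of $D$, except those at monochromatic external sides. A matching is determined by its long edges, and deleting a vertex changes the parity constraint at its triangle. Hence, for distinct $u,v\in U$ lying in triangles $t,t'$,
\begin{equation}\label{eq:delete}
Z(U)=Z^A,\qquad Z(U\setminus\{u,v\})\le Z^{A\sd t\sd t'}.
\end{equation}
Conversely, let $t\neq t'$. A configuration counted by $Z^{A\sd t\sd t'}$ leaves one or three vertices of $U$ uncovered by long edges in each of $t$ and $t'$. So there are $u\in U$ in $t$ and $v\in U$ in $t'$ with
\begin{equation}\label{eq:deleteconverse}
Z(U\setminus\{u,v\})\ge\tfrac19Z^{A\sd t\sd t'}.
\end{equation}

Label the three vertices of each triangle by the directions of their sides. The Fourier transform of $K$ is then
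\[
\hat K=\begin{pmatrix}J&w\Theta\\-w\Theta^{-1}&J\end{pmatrix},\qquad
J=\begin{pmatrix}0&1&-1\\-1&0&1\\1&-1&0\end{pmatrix},\qquad
\Theta=\operatorname{diag}(1,e^{i\theta},e^{i\varphi}).
\]
Put $q:=|1+e^{i\theta}+e^{i\varphi}|^2$. The matrix $\Theta J\Theta^{-1}J$ has trace $3-q$ and determinant $0$, and its adjugate has trace $q$. Therefore
\begin{equation}\label{eq:det}
\det\hat K=\det(w^2I+\Theta J\Theta^{-1}J)=w^4(w^2+3)+w^2(1-w^2)q>0,\qquad\forall w\in(0,1].
\end{equation}
Thus $K$ has a translation-invariant inverse $R$ whose entries decay exponentially in the distance.

We will use the following consequence. Let $Q$ be the set of vertices in the triangles of $z+\Lambda_m$. Suppose that $K\psi=0$ at every vertex of $Q$ whose neighbours all lie in $Q$. Then $K(\psi\mathbf 1_Q)$ is supported on $O(m)$ vertices next to $z+\partial\Lambda_m$, and $\psi\mathbf 1_Q=RK(\psi\mathbf 1_Q)$. So there is $c_0=c_0(\beta)>0$ such that
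\begin{equation}\label{eq:interior}
|\psi(a)|\le Ce^{-c_0m}\max_Q|\psi|\quad\text{for every vertex $a$ of a triangle containing $z$.}
\end{equation}

\subsubsection*{The periodic state}
Lemma \ref{lem:periodic} in the appendix constructs a Gibbs measure $\mu$ as a limit of measures on tori. It is invariant under translations, under the rotation of $\T$ by $2\pi/3$, and under $\sigma\mapsto-\sigma$. For every set $S$ of disjoint edges of $\F$ with finite vertex set $V$,
\begin{equation}\label{eq:local}
\mu(S\subset M(\sigma))=w(S)\,|\Pf R_V|.
\end{equation}
If $G$ and $G'$ are local functions of the spins in $\{z_2\le0\}$ and $\{z_2\ge k\}$ respectively, then
\begin{equation}\label{eq:rows}
|\mu(GG')-\mu(G)\mu(G')|\le e^{-ck}\|G\|_\infty\|G'\|_\infty .
\end{equation}
For $\pi\in\{\pm1\}^{\Lambda_n}$, the event $\{\sigma|_{\Lambda_n}=\pm\pi\}$ equals $\{S(\pi)\subset M(\sigma)\}$. Here $S(\pi)$ is the set of dimers that cover the vertices of the triangles of $\Lambda_n$ when $\sigma|_{\Lambda_n}=\pi$.

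\subsection{Proof of Theorem \ref{thm:main}}

Given two edge sets $O$ and $O'$, the \emph{cost} of a path in the hexagonal lattice is the number of its edges outside $O\sd O'$. For $t,t'\in D$, let $T_D(t,t')$ be the least cost of a path of internal edges from $t$ to $t'$. Call $A\subset D$ \emph{regular} if $Z^A>0$ and $A$ contains all but at most two of the non-boundary triangles.

Our first lemma provides cheap paths, whatever the boundary condition. Its proof is postponed until after that of the theorem.

\begin{lemma}\label{lem:cheap}
For every $\epsilon>0$ there is $n_0$ such that for $n\ge n_0$, for both choices of $D$, every regular $A$ and all $t,t'\in D$,
\[
\E_{\ell^A\times\ell^A}[T_D(t,t')]\le\epsilon n .
\]
\end{lemma}

XOR-ing with these paths shows that sources can be moved at subexponential cost.

\begin{lemma}\label{lem:xor}
For every $\epsilon>0$ there is $n_0$ such that for $n\ge n_0$, for both choices of $D$, every $A$ determined by boundary spins and all $t,t'\in D$,
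\[
e^{-\epsilon n}\le Z^{A\sd t\sd t'}/Z^A\le e^{\epsilon n}.
\]
\end{lemma}

\begin{proof}
Let $B$ be regular and let $\partial O=\partial O'=B$. Choose a self-avoiding path $\gamma$ from $t$ to $t'$ of cost $T_D(t,t')$, by a rule that depends only on $O\sd O'$. Consider the map
\[
(O,O')\longmapsto(O\sd\gamma,\;O'\sd\gamma).
\]
Both images have sources $B\sd t\sd t'$. The map preserves $O\sd O'$, and hence $\gamma$, so it is injective. An edge of $\gamma$ in $O\sd O'$ moves from one configuration to the other, which leaves $|O|+|O'|$ unchanged. Every other edge of $\gamma$ changes $|O|+|O'|$ by $\pm2$. By Jensen's inequality,
\[
\big(Z^{B\sd t\sd t'}/Z^B\big)^2\ge\E_{\ell^B\times\ell^B}\big[w^{2T_D(t,t')}\big]\ge w^{2\E_{\ell^B\times\ell^B}[T_D(t,t')]}.
\]
Now apply Lemma \ref{lem:cheap}, first with $B=A$ and then with $B=A\sd t\sd t'$. Both sets are regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
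Let $\epsilon:=c_0/100$. We may assume that $n$ is large. Fix $\xi$ and $\pi$. Let $U$ be the vertex set of the disc with boundary spins $\xi$, let $V$ be the vertex set of $S(\pi)$, and let $W:=U\setminus V$. Then $W$ is the vertex set of the annulus with boundary spins $\xi,\pi$.

The complement of $U$ in $\F$ is connected. So a cycle along which two perfect matchings of $U$ differ encloses only vertices of $U$, and these are matched among themselves. By (P1), all terms of $\Pf K_U$ have the same sign. The same holds for $\Pf K_W$, since adding $S(\pi)$ turns a matching of $W$ into one of $U$. Thus $|\Pf K_U|=Z(U)$ and $|\Pf K_W|=Z(W)$. By (P2), \eqref{eq:delete} and Lemma \ref{lem:xor},
\begin{equation}\label{eq:entries}
\text{all entries of $K_U^{-1}$ and $K_W^{-1}$ are at most $e^{\epsilon n}$ in absolute value.}
\end{equation}

We first compare the probabilities of $\{\sigma|_{\Lambda_n}=\pm\pi\}$. Let $X:=(K_U^{-1})_V$ and $Y:=R_V$. For $b\in V$, the function $\psi:=K_U^{-1}(\cdot,b)-R(\cdot,b)$ satisfies $K\psi=0$ at every vertex of $U$ whose neighbours all lie in $U$. By \eqref{eq:entries}, and \eqref{eq:interior} with $m=\lfloor n/2\rfloor$, the entries of $Y-X$ are $O(e^{\epsilon n-c_0n/2})$. The Schur complement formula
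\[
X^{-1}=K_V-K_{V,W}K_W^{-1}K_{W,V}
\]
and \eqref{eq:entries} show that the entries of $X^{-1}$ are $O(e^{\epsilon n})$. Since $|V|\le Cn^2$, (P3) and \eqref{eq:local} give
\begin{equation}\label{eq:even}
\left(\frac{\mu(\sigma|_{\Lambda_n}=\pm\pi)}{\mu^\xi_{2n}(\sigma|_{\Lambda_n}=\pm\pi)}\right)^2=\frac{\det Y}{\det X}=\det\big(I+X^{-1}(Y-X)\big)=1+O(e^{-cn}).
\end{equation}

It remains to show that $\pi$ and $-\pi$ are almost equally likely. We claim that
\begin{equation}\label{eq:odd}
\alpha:=\frac{|\mu^\xi_{2n}(\sigma|_{\Lambda_n}=\pi)-\mu^\xi_{2n}(\sigma|_{\Lambda_n}=-\pi)|}{\mu^\xi_{2n}(\sigma|_{\Lambda_n}=\pm\pi)}\le Ce^{-cn}.
\end{equation}
Let $\Gamma$ be the straight path in $\T$ from $(n,0)$ to $(2n,0)$. Obtain $K'$ from $K$ by reversing the orientation of the long edges that cross $\Gamma$. The parity of $|O(\sigma)\cap\Gamma|$ determines whether $\sigma|_{\Lambda_n}$ is $\pi$ or $-\pi$, so $|\Pf K'_W|=\alpha Z(W)$. We may assume that $\alpha>0$. By (P2), \eqref{eq:delete} and Lemma \ref{lem:xor}, the matrix $R':=(K'_W)^{-1}$ satisfies
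\begin{equation}\label{eq:twistedupper}
|R'(a,b)|\le e^{\epsilon n}/\alpha,\qquad\forall a,b\in W.
\end{equation}

Choose triangles $t,t'$ of the annulus with a side on $\partial\Lambda_n$ and on $\partial\Lambda_{2n}$, respectively. By \eqref{eq:deleteconverse} and Lemma \ref{lem:xor}, there are $u\in W$ in $t$ and $v\in W$ in $t'$ with $Z(W\setminus\{u,v\})\ge\frac19e^{-\epsilon n}Z(W)$.

We check that all terms of $\Pf K'_{W\setminus\{u,v\}}$ have the same sign. Let $\mathcal C$ be a cycle along which two perfect matchings of $W\setminus\{u,v\}$ differ. It encloses an even number of vertices of $W\setminus\{u,v\}$ and no vertex outside $U$. The set $V$ is connected and has even size. The vertex $u$ lies on the dodecagon of a site of $\partial\Lambda_n$, and every such dodecagon contains a vertex of $V$. Hence $u$, $V$ and the inner endpoint of $\Gamma$ are on the same side of $\mathcal C$. In the same way, $v$ and the outer endpoint of $\Gamma$ are outside $\mathcal C$. So $\mathcal C$ encloses an odd number of vertices of $\F$ exactly when it crosses $\Gamma$ an odd number of times. The sign from (P1) is therefore cancelled by the sign from the reversed edges. By (P2),
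\begin{equation}\label{eq:twistedlower}
|R'(u,v)|=\frac{Z(W\setminus\{u,v\})}{\alpha Z(W)}\ge\frac{e^{-\epsilon n}}{9\alpha}.
\end{equation}

Now let $\psi:=R'(\cdot,v)$, so that $K'_W\psi=0$ except at $v$. Put $n':=\lfloor3n/2\rfloor$ and $m:=\lfloor n/4\rfloor$. For $z\in\partial\Lambda_{n'}$, the path $\Gamma$ either misses $z+\Lambda_m$ or crosses it completely. After changing the sign of $\psi$ on one side of $\Gamma$, we may thus apply \eqref{eq:interior} in this box. By \eqref{eq:twistedupper}, we get $|\psi|\le Ce^{\epsilon n-c_0n/4}/\alpha$ on all triangles that touch $\partial\Lambda_{n'}$.

Let $W'$ be the set of vertices of $W$ in triangles of $\Lambda_{n'}$, so that $u\in W'$ and $v\notin W'$. The function $K'_W(\psi\mathbf 1_{W'})$ is supported on $O(n)$ vertices, and it involves only the values of $\psi$ just bounded. Using \eqref{eq:twistedupper} once more,
\[
|R'(u,v)|=\big|\big(R'K'_W(\psi\mathbf 1_{W'})\big)(u)\big|\le Cn\,e^{2\epsilon n-c_0n/4}/\alpha^2 .
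\]
Comparison with \eqref{eq:twistedlower} gives $\alpha\le Cn\,e^{3\epsilon n-c_0n/4}$, which proves \eqref{eq:odd}.

Since $\mu$ is invariant under $\sigma\mapsto-\sigma$, the estimate of the theorem follows from \eqref{eq:even} and \eqref{eq:odd}. The marginal of any Gibbs measure on $\Lambda_{2n}$ is a mixture of the measures $\mu^\xi_{2n}$. Letting $n\to\infty$ shows that it agrees with $\mu$ on every local event.
\end{proof}

\begin{remark}
When $t$ and $t'$ are boundary triangles, the path $\gamma$ in Lemma \ref{lem:xor} and two external edges form a loop through the ghost, as in \cite{JK}. Other forms of the XOR trick appear in \cite{CGHP,GR,HKK}. Exchanging a path between two copies is also the mechanism of the switching lemma \cite{Aiz}. The cancellation of signs behind \eqref{eq:twistedlower} is the familiar one between order and disorder variables \cite{KC}.
\end{remark}

The proof of Lemma \ref{lem:cheap} starts from the existence of long domain walls in the periodic state. Let $\mathcal E_n$ be the set of spin configurations with a domain wall of diameter at least $n/2$ inside $B:=[0,n]\times[0,3n]$.

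\begin{lemma}\label{lem:wall}
For $n\ge4$ and every fixed $\sigma'\in\{\pm1\}^{\Z^2}$, we have $\mu(\sigma\sigma'\in\mathcal E_n)\ge\frac12-e^{-cn}$.
\end{lemma}

\begin{proof}
Let $\tau:=\sigma\sigma'$. If a box of $\T$ has no monochromatic horizontal crossing, then both colours cross it vertically, so a domain wall joins its top to its bottom. The same holds with the directions exchanged.

Let $B_1:=[0,n]\times[0,n]$ and $B_2:=[0,n]\times[2n,3n]$, and define
\[
G_i:=\mathbf 1[\text{$\tau$ has a horizontal $+$ crossing of $B_i$}]-\mathbf 1[\text{$\tau$ has a horizontal $-$ crossing of $B_i$}].
\]
If $\tau\notin\mathcal E_n$, then $B_1$ and $B_2$ have monochromatic horizontal crossings, and $B$ has a monochromatic vertical crossing. The latter meets all of the former, so $G_1G_2=1$. Hence $\mu(G_1G_2)\ge1-2\mu(\tau\in\mathcal E_n)$. Each $G_i$ is odd in $\sigma$ and so has mean zero. By \eqref{eq:rows}, $\mu(G_1G_2)\le e^{-cn}$.
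\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loops}]
Apply Lemma \ref{lem:wall} with $\sigma'\equiv1$, and then Theorem \ref{thm:main} with $3n$ in place of $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cheap}]
We identify $z\in\Z^2$ with the triangle $\{z,z+e_1,z+e_2\}$. The triangles $z$ and $z+e_i$ are joined by a path of length two.

First let $(\sigma,\sigma')\sim\mu\times\mu$, and let $T$ be the least cost in the whole hexagonal lattice for $O=O(\sigma)$ and $O'=O(\sigma')$. The edges of cost zero are the domain walls of $\sigma\sigma'$. By \eqref{eq:rows} and rotation invariance, $\mu\times\mu$ is mixing under every nonzero translation. The subadditive ergodic theorem \cite{Kin} gives constants $\kappa(v)$ such that $T(0,kv)/k\to\kappa(v)$ in $L^1$ for each $v\in\Z^2$. The function $\kappa$ extends to a seminorm on $\mathbb R^2$. It is invariant under the rotation by $2\pi/3$, so it is either a norm or identically zero.

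Since $T$ is Lipschitz in both arguments, approximation by a finite grid shows that
\[
\frac1n\max_{z,z'\in\Lambda_{3n}}|T(z,z')-\kappa(z-z')|\longrightarrow0\quad\text{in probability.}
\]
If $\kappa$ were a norm, the probability that $\sigma\sigma'\in\mathcal E_n$ would tend to zero, contrary to Lemma \ref{lem:wall}. Hence $\kappa\equiv0$.

Fix a small $\eta>0$ and put $\delta:=\eta^2$. In the rest of the proof, $C$ does not depend on $\eta$. For integers $\rho>r\ge1$, let $T_\rho(z,\cdot)$ be the least cost among paths that stay in the triangles of $z+\Lambda_\rho$, and put
\[
f_z:=\frac1r\big(T_\rho(z,z+re_1)+T_\rho(z,z+re_2)\big)\in[0,4].
\]
Since $\kappa\equiv0$, we can choose $r$, and then $\rho$, so that $\E_{\mu\times\mu}[f_z]\le\delta$.

Next we transfer this bound to arbitrary boundary conditions. Let $d$ be given by Lemma \ref{lem:product} in the appendix for these $\rho$ and $\delta$. Let $m\ge2\rho+2$, and let $\mathcal Z$ be the intersection of $\Lambda_{m-\rho-1}$ with a coset of $d\Z^2$. On the spins in $\Lambda_{m-1}$, the density of $\mu^\xi_m$ with respect to $\mu$ is at most $e^{Cm}$, since $\mu$ is a Gibbs measure. Jensen's inequality and Lemma \ref{lem:product} give, for all $\xi,\xi'$,
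\[
\E_{\mu^\xi_m\times\mu^{\xi'}_m}\Big[\sum_{z\in\mathcal Z}f_z\Big]\le Cm+\log\E_{\mu\times\mu}\Big[\prod_{z\in\mathcal Z}e^{f_z}\Big]\le Cm+C\delta|\mathcal Z|.
\]
We sum over the $d^2$ cosets and then fix $m$ large, to obtain
\begin{equation}\label{eq:box}
\E_{\mu^\xi_m\times\mu^{\xi'}_m}\Big[\sum_{z\in\Lambda_{m-\rho-1}}f_z\Big]\le Cd^2m+C\delta m^2\le C\delta m^2,\qquad\forall\xi,\xi'.
\end{equation}

Now let $(O,O')\sim\ell^A\times\ell^A$, with $n$ large. Let $D^\eta$ be the set of $z\in\Z^2$ such that all triangles of $z+\Lambda_{\lfloor\eta n\rfloor}$ lie in $D$. Consider the sites $y$ within distance $m$ of $D^\eta$. The box $y+\Lambda_m$ contains no boundary triangle. As $A$ is regular, for all but at most $Cm^2$ of these $y$ every triangle of the box belongs to $A$. For such a $y$, condition $O$ and $O'$ on all edges that are not shared by two triangles of the box. Inside the box they are then the monochromatic edges of two independent spin configurations with some boundary conditions, so \eqref{eq:box} applies. Each $z\in D^\eta$ lies in $y+\Lambda_{m-\rho-1}$ for at least $m^2$ sites $y$. Summing over $y$ gives
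\begin{equation}\label{eq:average}
\sum_{z\in D^\eta}\E_{\ell^A\times\ell^A}[f_z]\le C\delta n^2+Cm^2 .
\end{equation}

Finally, join $t$ and $t'$ to two points of $D^{3\eta}$ by paths of length at most $C\eta n$. Join these points inside $D^{3\eta}$ by a broken line made of a bounded number of horizontal and vertical segments. Translate the broken line by an independent uniform element of $\Lambda_{\lfloor\eta n\rfloor}$, and call the result $L$. Then $L\subset D^\eta$, and each site lies on $L$ with probability at most $C/(\eta n)$. We traverse each segment of $L$ in steps of length $r$ and average over the $r$ possible starting offsets. This gives
\[
T_D(t,t')\le C\eta n+Cr+\sum_{z\in L}f_z .
\]
By \eqref{eq:average}, the right side has expectation at most
\[
C\eta n+Cr+\frac{C(\delta n^2+m^2)}{\eta n},
\]
which is at most $C\eta n$ for large $n$. Since $\eta$ is arbitrary, the lemma follows.
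\end{proof}

\section*{Appendix}

We prove here the two facts about the periodic state that were used above. Both come from the classical Pfaffian solution. The first lemma constructs the state, and the second shows that well-separated patterns are almost independent under it.

\begin{lemma}\label{lem:periodic}
As $N\to\infty$, the antiferromagnet on the torus $\Z^2/(N\Z\times4N\Z)$ converges to a Gibbs measure $\mu$. This measure is invariant under translations, the rotation by $2\pi/3$ and the spin flip, and it satisfies \eqref{eq:local} and \eqref{eq:rows}.
\end{lemma}

\begin{proof}
Let $N'\in\{2N,4N\}$, and let $Z_{N,N'}:=\sum_\sigma w^{|O(\sigma)|}$ on the torus $\Z^2/(N\Z\times N'\Z)$. Consider a perfect matching of the Fisher graph of this torus. Its unused long edges form an even subgraph of the hexagonal lattice, which has a homology class $h\in(\Z/2\Z)^2$. The matching is $M(\sigma)$ for two configurations $\sigma$ if $h=0$, and for none otherwise.

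Fix a horizontal and a vertical cycle of the torus, both far from the origin. For $j\in\{0,1\}^2$, obtain $K^j$ from $K$ by reversing the long edges that cross the first cycle if $j_1=1$, and those that cross the second if $j_2=1$. The sign of a matching in $\Pf K^{(0,0)}$ depends only on $h$ \cite{Kas,CR}. The parities of its numbers of crossings of the two cycles determine $h$, and conversely. Hence there are signs $s_j$, independent of the weights, such that
\begin{equation}\label{eq:four}
Z_{N,N'}=\frac12\sum_js_j\Pf K^j .
\end{equation}
This identity holds matching by matching.

The determinant of $K^j$ is the product of \eqref{eq:det} over an $N\times N'$ grid of momenta, shifted according to $j$. It does not vanish for $w\in(0,1]$. Therefore $s_j\Pf K^j=s_j'\sqrt{\det K^j}$, with signs $s'_j$ that do not depend on $w$. At $w=1$ we have $\sqrt{\det K^j}=2^{NN'}=Z_{N,N'}$, so $\sum_js_j'=2$. The function $\log\det\hat K$ is real analytic, so its Riemann sums converge exponentially fast. Writing $2F$ for its average, we obtain
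\begin{equation}\label{eq:torus}
\sqrt{\det K^j}=e^{NN'F}\big(1+O(e^{-cN})\big),\qquad Z_{N,N'}=e^{NN'F}\big(1+O(e^{-cN})\big).
\end{equation}

By \eqref{eq:four} and (P3), the probability of $\{S\subset M(\sigma)\}$ on the torus is a linear combination of the four numbers $\pm w(S)\Pf((K^j)^{-1})_V$, with a common sign. The coefficients $s_j\Pf K^j/(2Z_{N,N'})$ are bounded and add up to one. Each $(K^j)^{-1}$ converges entrywise to $R$, so the probability converges to the right side of \eqref{eq:local}. These probabilities and the flip symmetry determine the law of $\sigma$. Thus the torus measures converge, and the limit $\mu$ is a Gibbs measure. Its symmetries follow from \eqref{eq:local}, because $K$, and hence $R$, is invariant under translations and the rotation.

For \eqref{eq:rows}, consider the row-to-row transfer matrix
\[
\mathcal T(a,b):=w^{\frac12k(a)+\frac12k(b)+k(a,b)},\qquad a,b\in\{\pm1\}^{\Z/N\Z}.
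\]
Here $k(a)$ counts the monochromatic edges within a row, and $k(a,b):=\sum_i(\mathbf 1[a_i=b_i]+\mathbf 1[a_i=b_{i-1}])$ counts those between two rows. We have $\mathcal T^*=\mathcal T\Sigma$, where $\Sigma$ is a cyclic shift that commutes with $\mathcal T$ and satisfies $\Sigma^N=I$. So $\mathcal T$ is normal and $\mathcal T^{2N}=(\mathcal T^*\mathcal T)^N$.

Let $\lambda_0\ge\lambda_1\ge\cdots$ be the moduli of the eigenvalues of $\mathcal T$. Then $Z_{N,2N}=\sum_i\lambda_i^{2N}$ and $Z_{N,4N}=\sum_i\lambda_i^{4N}\le\lambda_0^{2N}Z_{N,2N}$. By \eqref{eq:torus},
\[
\sum_{i\ge0}(\lambda_i/\lambda_0)^{2N}\le Z_{N,2N}^2/Z_{N,4N}\le1+Ce^{-cN}.
\]
In particular, $\lambda_1/\lambda_0\le e^{-c}$ for large $N$. Put $P:=\mathcal T/\lambda_0$, and let $\Pi$ be the orthogonal projection onto its Perron vector $\Omega$, with $\|\Omega\|=1$.

Suppose that $G$ depends on the rows $-p,\dots,0$ and $G'$ on the rows $k,\dots,k+p$. On the torus of height $4N$, the expectation of $GG'$ is
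\[
\Tr\big(\mathbf GP^k\mathbf G'P^{4N-k-2p}\big)\big/\Tr P^{4N},
\]
where $\mathbf G$ is obtained by inserting $G$ into the product $P^p$, and similarly for $\mathbf G'$. Entrywise, $|\mathbf G|\le\|G\|_\infty P^p$, so $\|\mathbf G\|\le\|G\|_\infty$; likewise $\|\mathbf G'\|\le\|G'\|_\infty$. As $N\to\infty$, the trace norms of $P^{4N-k-2p}-\Pi$ and $P^{4N}-\Pi$ tend to zero. Hence the covariance of $G$ and $G'$ equals $\langle\Omega,\mathbf G(P^k-\Pi)\mathbf G'\Omega\rangle+o(1)$. Since $\|P^k-\Pi\|\le e^{-ck}$, this proves \eqref{eq:rows}.
\end{proof}

\begin{lemma}\label{lem:product}
For all $\rho\ge1$ and $\delta>0$ there is $d$ with the following property. Let $\mathcal Z$ be a finite subset of a coset of $d\Z^2$. For $z\in\mathcal Z$, let $F_z\ge0$ be a function of $(\sigma,\sigma')$ restricted to $z+\Lambda_\rho$, invariant under flipping either configuration. Then
\[
\E_{\mu\times\mu}\Big[\prod_{z\in\mathcal Z}F_z\Big]\le\prod_{z\in\mathcal Z}(1+\delta)^2\,\E_{\mu\times\mu}[F_z].
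\]
\end{lemma}

\begin{proof}
By linearity, it suffices to show that
\[
\mu\Big(\bigcap_{z\in\mathcal Z}E_z\Big)\le\prod_{z\in\mathcal Z}(1+\delta)\mu(E_z),
\]
where $E_z$ is the event that $\sigma$ equals a given pattern on $z+\Lambda_\rho$, up to sign. Write $E_z=\{S_z\subset M(\sigma)\}$ and let $V_z$ be the vertex set of $S_z$. For large $d$ the sets $V_z$ are disjoint.

Each $R_{V_z}$ is invertible by \eqref{eq:local}, since $\mu(E_z)>0$. Only finitely many such matrices occur, so their inverses are bounded in terms of $\rho$. Let $V:=\bigcup_zV_z$ and write $R_V=R_0(I+H)$, where $R_0$ is the block diagonal matrix with blocks $R_{V_z}$. By the decay of $R$, the absolute row sums of $H$ are at most some $\delta_d$, where $\delta_d\to0$ as $d\to\infty$, uniformly in $\mathcal Z$. Hence $|\det(I+H)|\le(1+\delta_d)^{|V|}$, and \eqref{eq:local} gives
\[
\mu\Big(\bigcap_{z\in\mathcal Z}E_z\Big)\le(1+\delta_d)^{|V|/2}\prod_{z\in\mathcal Z}\mu(E_z).
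\]
Since $|V|\le C\rho^2|\mathcal Z|$, the claim holds for large $d$.
\end{proof}

\end{document}
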